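\documentclass[11pt,leqno]{amsart}
\usepackage{amsthm,amssymb,amsmath,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\dv}{div}

\title{Stability of conical shocks in three-dimensional potential flow at all Mach numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the conical shock attached to a circular cone in steady potential flow persists globally under small perturbations, with no symmetry, of the body and of the incoming stream. This holds at every supersonic Mach number and along the whole weak branch up to its turning point, except at the one angle for which the flow on the cone is exactly sonic. The flow behind the shock may be supersonic, subsonic or of mixed type. Localized perturbations decay like $r^{-\alpha}$ for any $\alpha<3/2$. Earlier global results require a large Mach number and a flow of one type. The proof rests on a reduction to a generalized Sturm--Liouville problem whose weight may change sign.
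\end{abstract}

\maketitle

\section{Introduction}

Our subject is the shock attached to the tip of a cone in a supersonic stream, for the equations of steady potential flow in $\R^3$:
\begin{equation}\label{pf}
\dv(\rho\nabla\Phi)=0,\qquad \tfrac12|\nabla\Phi|^2+h(\rho)=\tfrac12q_0^2+h(\rho_0).
\end{equation}
Here $U=\nabla\Phi$ is the velocity, $q=|U|$ the speed, $c=\sqrt{p'(\rho)}$ the sound speed, $M=q/c$ the Mach number, and $h'=c^2/\rho$. The pressure law is smooth with $p'>0$ and $p''\ge0$; for example, $p=\rho^\gamma$ with $\gamma\ge1$. The second equation determines $\rho=\rho(U)$. The unperturbed stream has potential $q_0x_3$, density $\rho_0$ and speed $q_0>c_0:=c(\rho_0)$.

On the body the normal derivative of $\Phi$ vanishes. Across a shock with upstream potential $\Phi_0$ and velocity $U_0=\nabla\Phi_0$, the density increases and
\begin{equation}\label{rh}
\Phi=\Phi_0,\qquad \big(\rho(U)U-\rho(U_0)U_0\big)\cdot(U-U_0)=0 .
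\end{equation}

Let $(r,\theta,\phi)$ be spherical coordinates about the $x_3$-axis, and let $\theta_M=\arcsin(c_0/q_0)$ be the Mach angle. The \emph{conical flows} of Taylor and Maccoll \cite{TM,CF} are the solutions
\begin{equation}\label{con}
\bar\Phi=r\,u(\theta),\qquad \theta_c\le\theta\le\theta_s,
\end{equation}
in the layer between a solid cone $\theta=\theta_c$ and a shock $\theta=\theta_s$. They form a one-parameter family.

\begin{proposition}\label{exist}
{\rm(i)} Each $\theta_s\in(\theta_M,\pi/2)$ determines a conical flow, in which $M$ increases strictly from the cone to the shock. The cone angle $\theta_c=\Theta(\theta_s)$ is smooth and positive, and tends to $0$ at both ends of the interval.

{\rm(ii)} The derivative $\Theta'$ has a first zero $\theta_d$, and $\Theta'>0$ on $(\theta_M,\theta_d)$. There is $\theta_*\in(\theta_M,\theta_d)$ such that the flow on the cone is supersonic for $\theta_M<\theta_s<\theta_*$, sonic for $\theta_s=\theta_*$, and subsonic for $\theta_*<\theta_s\le\theta_d$.
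\end{proposition}

This picture is classical; we prove it along the way. We call $\theta_M<\theta_s<\theta_d$ the \emph{weak branch}. We neither use nor prove that $\theta_d$ is the only critical point of $\Theta$. In the classical computations it is, and $\Theta(\theta_d)$ is then the detachment angle. For $\theta_s$ slightly above $\theta_*$ the layer contains a sonic cone, across which \eqref{pf} changes type.

Whether these flows are stable is a question going back to Courant and Friedrichs \cite{CF}. Existence near the tip of a perturbed cone was proved by Chen \cite{Ch}. The global results known to us all assume that $q_0/c_0$ is sufficiently large. For supersonic layers and axisymmetric perturbations, they are due to Lien--Liu \cite{LL}, Wang--Zhang \cite{WZ} and Chen--Kuang--Zhang \cite{CKZ} in $BV$, and to Chen--Xin--Yin \cite{CXY}, Cui--Yin \cite{CY} and Hu--Zhang \cite{HZ} for piecewise smooth flows; see the review in \cite{CPZ}. Without symmetry, Xin--Yin \cite{XiY} treated a perturbed body with an artificial Dirichlet condition. Li--Witt--Yin \cite{LWY}, the closest earlier work, treated a perturbed stream past an exact solid cone. Subsonic layers were studied by Chen--Fang \cite{ChF} and Xu--Yin \cite{XY1,XY2}. We know of no stability result for a layer of mixed type.

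\subsection{Main results}
Linearize the free boundary problem about \eqref{con}. We call $\mu\in\mathbb C$ an \emph{eigenvalue} if the linearized problem has a nonzero solution $r^\mu e^{ij\phi}Y(\theta)$ for some $j\in\mathbb Z$. The velocity of such a mode has size $r^{\Re\mu-1}$, so the critical line is $\Re\mu=1$.

\begin{theorem}\label{spec}
For every conical flow, all eigenvalues with $\Re\mu\ge-1/2$ are real and positive. On the weak branch they are greater than $1$, and for $\theta_s\le\theta_*$ there are none. At $\theta_s=\theta_d$, $\mu=1$ is an eigenvalue.
\end{theorem}

\begin{proof}
Combine Lemmas \ref{complex}, \ref{negative}, \ref{one} and Corollary \ref{coercive}.
\end{proof}

Eigenvalues greater than $1$ belong to modes that decay toward the vertex, and express the upstream influence of a subsonic region.

For the nonlinear problem, put $\tau=\log r$. All $C^k$ norms are taken in the variables $(\tau,\phi,\theta)$, so they are invariant under dilation. Fix a small $\theta_0>0$. The \emph{data} consist of a body with surface $\theta=\theta_c+b(\tau,\phi)$, $\tau\in\R$, and an upstream solution $\Phi_0$ of \eqref{pf} in $\theta\ge\theta_s-\theta_0$. Their size is
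\[
E(\tau)=\|b\|_{C^7}+\|(\Phi_0-q_0x_3)/r\|_{C^7},\qquad \eps=\sup_\tau E(\tau),
\]
where the norms are taken over $|\log r-\tau|\le1$, $|\theta-\theta_s|\le\theta_0$. For two sets of data, $E_{12}(\tau)$ is the same norm of their difference.

A \emph{solution} consists of a shock $\theta=\theta_s+s(\tau,\phi)$ and a $C^2$ potential $\Phi$ in the closed layer between body and shock, satisfying \eqref{pf}, \eqref{rh} and the slip condition. We extend $u$ slightly beyond $[\theta_c,\theta_s]$ as a solution of its ODE.

\begin{theorem}\label{main}
Let $q_0>c_0$, $\theta_s\in(\theta_M,\theta_d)$, $\theta_s\ne\theta_*$, and $0<\alpha<3/2$. There are $\eps_0,\eta,C>0$ such that the following hold for data with $\eps\le\eps_0$.

{\rm(a)} There is a global solution with
\begin{equation}\label{bound}
\|s\|_{C^2}+\|(\Phi-\bar\Phi)/r\|_{C^2}\le C\eps .
\end{equation}
It is the only solution for which the left side is at most $C\eps_0$.

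{\rm(b)} For two sets of data, at points with $\log r=T$ (common to both layers, in the case of the second term),
\begin{equation}\label{diff}
|s_1-s_2|+|\nabla\Phi_1-\nabla\Phi_2|\le C\Big(\int_\R\min\{e^{2\alpha(\tau-T)},e^{-2\eta(\tau-T)}\}\,E_{12}(\tau)^2\,d\tau\Big)^{1/2}.
\end{equation}

{\rm(c)} If $\theta_s<\theta_*$ and the data are unperturbed for $r\le r_1$, then the solution equals \eqref{con} for $r\le r_1/C$.
\end{theorem}

The proof is in Section \ref{s:nonlinear}. The data need not decay at the vertex or at infinity.

\begin{corollary}\label{cor}
In the setting of Theorem \ref{main}, dilation-invariant data produce a dilation-invariant flow; an example is a slightly elliptic cone at small incidence. If other data converge to such data, in the sense that $E_{12}(\tau)\to0$ as $\tau\to\infty$, then the velocities and shock angles converge as $r\to\infty$. The rate is $r^{-\beta}$ if $E_{12}=O(r^{-\beta})$ with $0<\beta<\alpha$, and $r^{-\alpha}$ if the data agree for large $r$.
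\end{corollary}

\begin{proof}
The first claim follows from uniqueness, and the others from \eqref{diff}.
\end{proof}

Thus the large Mach number hypothesis is removed, the body and the stream may both be perturbed without symmetry, and layers of mixed type are included. For comparison, the decay rate in \cite{CXY} is $r^{-1/4}$. The endpoint $\theta_d$ cannot be included; see Remark \ref{sharp}.

\subsection{Discussion and open problems}
The method comes from the work of Sukhtayev, Yang and Zumbrun \cite{SYZ} on hydraulic shocks. They use a Liouville transformation that depends on the spectral parameter. It turns the eigenvalue problem into a self-adjoint quadratic pencil with a Robin condition at the shock. They exclude complex eigenvalues by a sign argument, and real ones by monotonicity of the profile and homotopy.

We apply this scheme with $\log r$ in the role of time. The outcome is the explicit pencil \eqref{pencil}--\eqref{robin}, so no asymptotic expansion of the profile is needed. One hypothesis of \cite{SYZ} fails: the weight of the pencil has the sign of $M-1$. However, the same weight multiplies both powers of $\mu$, and it can be eliminated. In physical variables this elimination is a multiplier identity that does not see the type of the equation, and this is what yields the nonlinear theorem.

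Two further tools are borrowed. The shock is fixed by a variant of the partial hodograph transformation of \cite{MT,Ch}. The auxiliary multiplier used at the sonic cone is of the kind familiar for equations of mixed type \cite{Fr,Ku,WXY}.

The angle $\theta_*$ remains open. There our estimate degenerates on the body, and perturbations can create supersonic pockets, so an obstruction like that of Morawetz \cite{Mo} is conceivable. We also do not know the best decay rate. Since $\mu=-1$ is always an eigenvalue, the rate for the linearized problem cannot exceed $2$. Our results concern steady potential flow only, and the nonlinear ones only the weak branch.

\section{Profiles and reduction to a scalar ODE}

\subsection{Profiles}\label{s:profiles}
Write $U=ue_r-we_\theta$, where $w=-u'$. Put $w_0=q_0\sin\theta_s>c_0$, and let the subscript $s$ denote values just behind the shock. Conditions \eqref{rh} read
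\[
u_s=q_0\cos\theta_s,\qquad \rho_sw_s=\rho_0w_0,\qquad h(\rho_s)+\tfrac12w_s^2=h(\rho_0)+\tfrac12w_0^2 .
\]
The function $h(\rho)+(\rho_0w_0/\rho)^2/2$ decreases at $\rho_0$, has a single critical point, and tends to $+\infty$ with $\rho$. So there is a unique solution with $\rho_s>\rho_0$. It is smooth in $\theta_s$ and has $w_s<c_s$. The jump $\Delta:=w_0-w_s>0$ tends to $0$ as $\theta_s\downarrow\theta_M$. We show in Appendix \ref{app} that
\begin{equation}\label{prandtl}
w_sw_0\le c_s^2 .
\end{equation}

In the layer, \eqref{pf} becomes $(\rho w\sin\theta)'=2\rho u\sin\theta$. Let $U_R=u\sin\theta-w\cos\theta$ and $U_3=u\cos\theta+w\sin\theta$ be the velocity components away from and along the axis. Since $\rho'/\rho=-(q^2)'/(2c^2)$, the equation is
\begin{equation}\label{tm}
u'=-w,\qquad w'=u+n,\qquad n:=\frac{c^2U_R}{(c^2-w^2)\sin\theta}.
\end{equation}
It follows that
\begin{equation}\label{ids}
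U'=-ne_\theta,\qquad U_R'=-n\cos\theta,\qquad U_3'=n\sin\theta,\qquad (q^2)'=2wn .
\end{equation}

At the shock, $U_R=\Delta\cos\theta_s>0$. Now let $\theta$ decrease. As long as $0<w<c$ and $U_R>0$, we have $n>0$. Hence $w$ and $q$ decrease, while $u$, $U_R$, $\rho$ and $c$ do not decrease. Therefore
\begin{equation}\label{mono}
c^2-w^2\ge c_s^2-w_s^2>0,\qquad \Delta\cos\theta_s\le U_R\le q_0\sin\theta,\qquad w'\ge u\ge u_s>0 .
\end{equation}
So the solution continues until $w$ has a simple zero, at some $\theta_c>0$. This zero depends smoothly on $\theta_s$. Moreover,
\begin{equation}\label{mach}
M'>0\quad\text{and}\quad (q^2-c^2)'>0\qquad\text{on }(\theta_c,\theta_s].
\end{equation}
In Appendix \ref{app} we check that $\Theta\to0$ at both ends of $(\theta_M,\pi/2)$, and that the whole layer is supersonic for $\theta_s$ near $\theta_M$. This proves Proposition \ref{exist}(i).

\subsection{Reduction to Sturm--Liouville form}\label{s:red}
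A perturbation $\psi$ of the potential satisfies, to first order, $\dv(A\nabla\psi)=0$, where $A=\rho(I-U\otimes U/c^2)$. The nonzero entries of $A$ are
\[
A_{rr}=\rho(1-u^2/c^2),\quad A_{r\theta}=A_{\theta r}=\rho uw/c^2,\quad A_{\theta\theta}=\rho(1-w^2/c^2),\quad A_{\phi\phi}=\rho .
\]
Define $B$ and the new variable $t$ by
\begin{equation}\label{B}
B'=\frac{A_{r\theta}}{A_{\theta\theta}}=\frac{uw}{c^2-w^2},\qquad B(\theta_s)=0,\qquad t=\tau-B(\theta),
\end{equation}
and set
\begin{equation}\label{coef}
P=e^B\rho\sin\theta\,\Big(1-\frac{w^2}{c^2}\Big),\qquad S=\frac{e^B\rho}{\sin\theta},\qquad W=e^B\rho\sin\theta\,\frac{q^2-c^2}{c^2-w^2},\qquad \kappa=\rho_s\cos\theta_s .
\end{equation}
The quantities $P$, $S$ and $\kappa$ are positive, and $W$ has the sign of $M-1$.

Let $\psi_\theta$ denote the derivative at fixed $t$. Then
\[
J:=r\sin\theta\,(A\nabla\psi)_\theta=e^{-B}P\psi_\theta,\qquad r\sin\theta\,(A\nabla\psi)_r=B'J-e^{-B}W\psi_t .
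\]
Here $(A\nabla\psi)_\theta$ and $(A\nabla\psi)_r$ are components, and we used $A_{rr}A_{\theta\theta}-A_{r\theta}^2=\rho^2(1-M^2)$. The $\theta$-derivative at fixed $r$ is $\p_\theta-B'\p_t$, so the mixed derivatives cancel in the divergence:
\begin{equation}\label{lin}
-e^Br^2\sin\theta\,\dv(A\nabla\psi)=W(\psi_{tt}+\psi_t)-(P\psi_\theta)_\theta-S\psi_{\phi\phi}.
\end{equation}
On the cone $B'=0$, and the slip condition is $\psi_\theta=0$.

Next, let the shock move to $\theta_s+\zeta$. To first order, continuity of the potential gives $\psi+r\Delta\zeta=0$. By \eqref{ids}, the downstream velocity at the displaced shock changes by $\dot U=\nabla\psi-n\zeta e_\theta$. At the unperturbed shock,
\[
U-U_0=\Delta e_\theta,\qquad \rho U-\rho_0U_0=\rho\Delta\cot\theta_s\,e_r,\qquad A_{\theta\theta}\,n=\rho\Delta\cot\theta_s .
\]
So the first variation of the second expression in \eqref{rh} is
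\begin{equation}\label{linrh}
\Delta(A\dot U)_\theta+\rho\Delta\cot\theta_s\,\dot U\cdot e_r=\frac{\Delta}{r\sin\theta_s}\big(P\psi_\theta+\kappa(\psi_t+\psi)\big).
\end{equation}

For a mode $\psi=r^\mu e^{ij\phi}Y(\theta)$, passing from $\tau$ to $t$ is the Liouville transformation $v=e^{\mu B}Y$, since $\psi=e^{\mu t}e^{ij\phi}v(\theta)$.

\medskip
{\bf Summary.} A number $\mu$ is an eigenvalue exactly when, for some $j\in\mathbb Z$, there is a nonzero solution of
\begin{gather}
-(Pv')'+j^2Sv+\mu(\mu+1)Wv=0,\label{pencil}\\
v'(\theta_c)=0,\qquad (Pv')(\theta_s)+(\mu+1)\kappa\,v(\theta_s)=0.\label{robin}
\end{gather}

\section{Spectral stability of conical shocks}

Integrals in this section are over $(\theta_c,\theta_s)$. Multiplying \eqref{pencil} by $\bar v$ and integrating gives
\begin{equation}\label{id}
I_1+\mu(\mu+1)I_0+(\mu+1)I_s=0,
\end{equation}
where
\[
I_1=\int(P|v'|^2+j^2S|v|^2),\qquad I_0=\int W|v|^2,\qquad I_s=\kappa|v(\theta_s)|^2 .
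\]
An eigenfunction has $I_s>0$, since otherwise $v=v'=0$ at $\theta_s$. The sign of $I_0$ is unknown.

\subsection{Nonexistence of complex eigenvalues}

\begin{lemma}\label{complex}
Every eigenvalue with $\Re\mu\ge-1/2$ is real.
\end{lemma}

\begin{proof}
Suppose $\mu$ is not real. Divide \eqref{id} by $\mu(\mu+1)$ and take imaginary parts. The term $I_0$ drops out, and we get
\[
(2\Re\mu+1)I_1+|\mu+1|^2I_s=0 .
\]
This is impossible for $\Re\mu\ge-1/2$.
\end{proof}

\subsection{Nonexistence of real eigenvalues}
For real $m$, define on $H^1(\theta_c,\theta_s)$ the form
\[
Q_m(v)=\int\big(P|v'|^2+m(m+1)W|v|^2\big)+(m+1)\kappa|v(\theta_s)|^2 .
\]
By \eqref{id}, an eigenfunction with $\mu=m$ has $Q_m(v)\le0$. We call $Q_m$ \emph{coercive} if it dominates a positive multiple of $\|v\|_{H^1}^2$.

The monotonicity \eqref{mach} gives the following Hardy inequality, proved in Appendix \ref{app}. For some $\kappa_0\in[0,\kappa)$,
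\begin{equation}\label{hardy}
\int W|v|^2\le4\int P|v'|^2+2\kappa_0|v(\theta_s)|^2 .
\end{equation}

\begin{lemma}\label{negative}
No conical flow has an eigenvalue in $[-1/2,0]$, and $Q_m$ is coercive for $-1/2<m\le0$.
\end{lemma}

\begin{proof}
For $-1/2\le m\le0$ we have $m(m+1)\le0$. So \eqref{hardy} gives
\[
Q_m(v)\ge(2m+1)^2\int P|v'|^2+\tfrac12(\kappa-\kappa_0)|v(\theta_s)|^2 .
\]
Both claims follow, because $I_s>0$ for an eigenfunction.
\end{proof}

\begin{lemma}\label{one}
Proposition \ref{exist}{\rm(ii)} holds, and $Q_1$ is coercive on the weak branch. At $\theta_s=\theta_d$, $\mu=1$ is an eigenvalue.
\end{lemma}

\begin{proof}
Differentiate the family \eqref{con} with respect to $\theta_s$. This gives a solution $\psi=e^tZ(\theta)$ of the linearized equation and shock condition, with $Z=e^B\p_{\theta_s}u$ and $\zeta=1$. Thus $Z$ solves \eqref{pencil} and the second condition in \eqref{robin} for $\mu=1$, $j=0$, and $Z(\theta_s)=-\Delta$. Any other solution of these two equations is a multiple of $Z$.

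Differentiating $w(\Theta(\theta_s);\theta_s)=0$, and using $w'=2u$ on the cone, we find
\[
Z'(\theta_c)=2e^{B(\theta_c)}u(\theta_c)\,\Theta'(\theta_s).
\]
Hence $\mu=1$ is an eigenvalue with $j=0$ if and only if $\Theta'(\theta_s)=0$.

Let $\lambda(\theta_s)$ be the minimum of $Q_1$ on the unit sphere of $L^2$. It is continuous in $\theta_s$, and $Q_1$ is coercive exactly when $\lambda>0$. If $\lambda=0$, a minimizer solves \eqref{pencil}--\eqref{robin} with $\mu=1$, $j=0$, so $\Theta'=0$. Conversely, $\Theta'=0$ gives $Q_1(Z)=0$, so $\lambda\le0$.

If $W\ge0$, then $\lambda>0$. This is the case for $\theta_s$ near $\theta_M$, so $\Theta'\ne0$ there. Since $\Theta$ is positive and tends to $0$ at both endpoints, $\Theta'$ is positive near $\theta_M$ and has a first zero $\theta_d$. By continuity, $\lambda>0$ on all of $(\theta_M,\theta_d)$.

On the weak branch, $Z$ has no zero in $[\theta_c,\theta_s]$. Indeed, if $Z(\theta_1)=0$, then the function equal to $Z$ on $[\theta_1,\theta_s]$ and to $0$ elsewhere would have $Q_1=0$. So $Z<0$, and the speed $u(\Theta(\theta_s);\theta_s)$ on the cone has derivative $e^{-B(\theta_c)}Z(\theta_c)<0$. The Mach number on the cone is therefore strictly decreasing along the weak branch.

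This Mach number exceeds $1$ near $\theta_M$. At $\theta_d$ we have $\lambda\le0$, so $W$ is negative somewhere, and by \eqref{mach} the flow on the cone is subsonic. This defines $\theta_*$.
\end{proof}

\begin{corollary}\label{coercive}
For each flow on the weak branch there is $\eta>0$ such that $Q_m$ is coercive for $-1/2<m\le1+\eta$, uniformly on compact subsets. If $\theta_s\le\theta_*$, then $Q_m$ is coercive for all $m>-1/2$.
\end{corollary}

\begin{proof}
Let $0\le m\le1$. If $\int W|v|^2\ge0$, then $Q_m(v)\ge Q_0(v)$. Otherwise, comparing term by term, $Q_m(v)/(m+1)\ge Q_1(v)/2$. Now use Lemmas \ref{negative} and \ref{one}, and the fact that coercivity is an open condition in $m$. If $\theta_s\le\theta_*$, then $W\ge0$, and $Q_m\ge Q_0$ for all $m\ge0$.
\end{proof}

\begin{remark}\label{sharp}
Theorem \ref{main}(a) fails at $\theta_s=\theta_d$. If it held there, then by uniqueness a small constant $b$ would produce an axisymmetric conical flow. Its shock angle $\theta_d+O(b)$ would satisfy $\Theta(\theta_d+O(b))=\Theta(\theta_d)+b$, contradicting $\Theta'(\theta_d)=0$.
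\end{remark}

\section{Nonlinear stability of conical shocks}\label{s:nonlinear}

Fix $\theta_s$ and $\alpha$ as in Theorem \ref{main}, and $\eta$ as in Corollary \ref{coercive}. We work on
\[
\Omega=\{z=(t,\phi,y)\in\R\times\mathbb S^1\times(\theta_c,\theta_s)\},
\]
with boundary components $\Gamma=\{y=\theta_c\}$ and $\Sigma=\{y=\theta_s\}$. The symbol $\p v$ denotes the full gradient in $z$, and the coefficients \eqref{coef} are evaluated at $y$.

\subsection{Reduction to a fixed domain}
Write $\bar\Phi-q_0x_3=e^tD(\theta)$, so that $D(\theta_s)=0$ and $D'(\theta_s)=\Delta$. For small $v\in\R$, define $\zeta(v)$ by $D(\theta_s+\zeta)=-v$. Take cutoffs $\chi_c,\chi_s$ with disjoint supports, equal to $1$ near $\theta_c$ and $\theta_s$ respectively, with $\chi_s$ supported in $|y-\theta_s|<\theta_0/2$.

Given $(z,v)$, put $\theta=y+\chi_s(y)\zeta(v)$ and $\tau=t+B(\theta)$. Let $X(z,v)\in\R^3$ be the point whose log-radius, azimuth and polar angle are
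\begin{equation}\label{map}
\tau-\chi_c(y)(y-\theta_c)b_\tau,\qquad \phi-\chi_c(y)(y-\theta_c)\frac{b_\phi}{\sin^2(\theta_c+b)},\qquad \theta+\chi_c(y)b,
\end{equation}
with $b$ evaluated at $(\tau,\phi)$. To this point assign the potential
\begin{equation}\label{pot}
\Phi=e^\tau u(\theta)+e^tv+\chi_s(y)(\Phi_0-q_0x_3)(X).
\end{equation}

For small $\eps$, the map $(z,v)\mapsto(X,\Phi)$ is a change of variables near $v=0$, also for $y$ slightly outside $[\theta_c,\theta_s]$. It sends $y=\theta_c$ to the body. Near $y=\theta_s$ we have $\Phi-\Phi_0=e^t(D(y+\zeta(v))+v)$, which vanishes exactly when $y=\theta_s$.

So functions $v(z)$ that are small in $C^2(\bar\Omega)$ correspond to pairs $(s,\Phi)$ with $\Phi=\Phi_0$ on the shock and with small left side in \eqref{bound}. The two norms are comparable up to $O(\eps)$. Define
\[
\cL=W(\p_t+1)(\p_t+2)-\p_yP\p_y-S\p_\phi^2,\qquad \cB=P\p_y+\kappa(\p_t+2).
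\]

\begin{lemma}\label{fixed}
Under this correspondence, the free boundary problem is equivalent to
\begin{equation}\label{nl}
\begin{gathered}
\cL v=a^{ij}(z,v,\p v)\p_i\p_jv+F(z,v,\p v)\ \text{ in }\Omega,\\
v_y=0\ \text{ on }\Gamma,\qquad \cB v=G(z,v,\p v)\ \text{ on }\Sigma,
\end{gathered}
\end{equation}
where the coefficients have the following properties.

{\rm(i)} The matrix $a$ is symmetric, $a^{yy}=0$, and $a^{yt}=a^{y\phi}=0$ at points of $\Gamma$ where $v_y=0$.

{\rm(ii)} For unperturbed data, $a,F,G$ are smooth and independent of $(t,\phi)$. At $(v,\p v)=0$, $a$ vanishes, and $F,G$ vanish to second order.

{\rm(iii)} For two sets of data, the functions $a,F,G$ differ on $|t-T|\le1$ by at most $C\sup_{|\tau-T|\le C}E_{12}(\tau)$, in the $C^4$ norm with respect to all their arguments.
\end{lemma}

\begin{proof}
By the chain rule, $\nabla\Phi$ is a function of $(z,v,\p v)$. Hence $\dv(\rho\nabla\Phi)$ is affine in $\p^2v$. Multiply it by $-e^{B-t}r^2\sin\theta$, and multiply the second expression in \eqref{rh} by $\sin\theta_s/\Delta$. The powers of $e^t$ cancel. The resulting coefficients are smooth functions of $(y,v,\p v)$, of three derivatives of $b$, and of two derivatives of $(\Phi_0-q_0x_3)/r$. This gives (iii).

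For unperturbed data, \eqref{pot} reads $\Phi=\bar\Phi(X)+e^tv$, and $X$ has coordinates $(t,\phi,y)$ when $v=0$. So the linearization at $v=0$ is that of Section \ref{s:red} with $\psi=e^tv$. By \eqref{lin} and \eqref{linrh}, it is $(\cL,\cB)$. We multiply the equation by a factor close to $1$ to make the coefficient of $v_{yy}$ equal to $-P$. This does not change the linearization, and it gives (ii) and $a^{yy}=0$.

Near $\Gamma$, the map $X$ does not depend on $v$, and the second-order coefficients are proportional to $A\nabla z^i\cdot\nabla z^j$, with $A$ evaluated at $\nabla\Phi$. Since $B'(\theta_c)=0$, \eqref{map} shows that $\p_yX$ is normal to the body on $\Gamma$. There $\nabla y$ is normal to the body, and $\nabla t,\nabla\phi$ are tangent to it. Also $\p_y\Phi=e^tv_y$ on $\Gamma$, so the slip condition is $v_y=0$. When it holds, $A\nabla y=\rho\nabla y$, and (i) follows.
\end{proof}

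\subsection{Linear estimates}
We study the problem
\begin{equation}\label{linear}
\cL v=a^{ij}(z)\p_i\p_jv+f\ \text{ in }\Omega,\qquad v_y=0\ \text{ on }\Gamma,\qquad \cB v=g\ \text{ on }\Sigma .
\end{equation}
For $l\in\mathbb Z$, let $\Omega_l,\Sigma_l$ be the parts of $\Omega,\Sigma$ with $l<t<l+1$. Set
\[
[v]_{k,l}=\|v\|_{H^{k+1}(\Omega_l)}+\|(v,\p v)\|_{H^k(\Sigma_l)},\qquad [f,g]_{k,l}=\|f\|_{H^k(\Omega_l)}+\|g\|_{H^k(\Sigma_l)} .
\]
For either bracket, and a weight $\omega(t)$, put
\[
\|\cdot\|_k=\sup_l[\,\cdot\,]_{k,l},\qquad \|\cdot\|_{k,\omega}^2=\sum_l\omega(l)^2[\,\cdot\,]_{k,l}^2 .
\]

Choose a smooth $\omega_0>0$ such that $m:=1-\omega_0'/\omega_0$ increases from $1-\alpha$ to $1+\eta$, is constant outside a bounded interval, and has $|m'|\le\delta_0$. The small number $\delta_0$ is fixed below. Then $\omega_0$ is comparable to $\min\{e^{\alpha t},e^{-\eta t}\}$. With $\omega_T(t)=\omega_0(t-T)$, the norm $\sup_T\|\cdot\|_{k,\omega_T}$ is equivalent to $\|\cdot\|_k$.

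\begin{proposition}\label{linprop}
There are $\eps_1,C>0$ with the following property. Suppose that $a$ is symmetric, $a^{yy}=0$, $a^{yt}=a^{y\phi}=0$ on $\Gamma$, and $\sup_l\|a\|_{H^3(\Omega_l)}\le\eps_1$.

{\rm(a)} Let $0\le k\le3$, and let $v$ solve \eqref{linear} with $\sup_l\|v\|_{H^{\max(k+1,2)}(\Omega_l)}<\infty$. Then, for all $T$,
\begin{equation}\label{est}
\|v\|_{k,\omega_T}\le C\|f,g\|_{k,\omega_T}.
\end{equation}

{\rm(b)} If $\|f,g\|_3<\infty$, then \eqref{linear} has a unique solution with $\|v\|_3<\infty$, and $\|v\|_3\le C\|f,g\|_3$.
\end{proposition}

\begin{proof}
In Steps 1 and 2 we allow $\omega=\omega_T$ or $\omega\equiv1$. In the latter case we assume $v\in H^{\max(k+1,2)}(\Omega)$.

\smallskip
\emph{Step 1: the case $k=0$.} Put $V=\omega v$ and $m=1-\omega'/\omega$. Then
\begin{align*}
\omega\cL v&=W\big(V_{tt}+(2m+1)V_t+(m(m+1)+m')V\big)-(PV_y)_y-SV_{\phi\phi},\\
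\omega g&=PV_y+\kappa\big(V_t+(m+1)V\big)\quad\text{on }\Sigma .
\end{align*}
Define
\[
\mathcal E_1=\int_\Omega(V^2+V_y^2+V_\phi^2)+\int_\Sigma(V^2+V_t^2),\qquad \mathcal E_2=\int_\Omega V_t^2+\int_\Sigma V_\phi^2 .
\]
The boundary condition gives $\int_\Sigma V_y^2\le C\mathcal E_1+C\|\omega g\|_{L^2}^2$. So it suffices to bound $\mathcal E_1+\mathcal E_2$.

The first multiplier is $N_1V=V_t+(2m+1)V$. For constant $m$,
\[
W\big(V_{tt}+(2m+1)V_t\big)N_1V=\tfrac12\p_t\big(W(N_1V)^2\big),
\]
whatever the sign of $W$. Let $\tilde Q_m(V)=\int_{\mathbb S^1}\big(Q_m(V)+\int SV_\phi^2\,dy\big)d\phi$. Integrating the remaining terms by parts, we obtain
\begin{equation}\label{first}
\int_\Omega\omega\cL v\,N_1V+\int_\Sigma\omega g\,N_1V=\int_\R(2m+1)\tilde Q_m(V)\,dt+\kappa\int_\Sigma V_t^2+O(\delta_0)(\mathcal E_1+\mathcal E_2).
\end{equation}
The last term collects the contributions of $m'$. We have $2m+1\ge3-2\alpha>0$. By Corollary \ref{coercive}, the first two terms on the right dominate $c_1\mathcal E_1$ for some $c_1>0$.

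The second multiplier is $N_2V=(y-\theta_c)V_y-KWV$, with $K$ constant. Integration by parts gives
\begin{equation}\label{second}
\int_\Omega\omega\cL v\,N_2V=\int_\Omega\Big(\tfrac12\big((y-\theta_c)W\big)'+KW^2\Big)V_t^2+\tfrac12(\theta_s-\theta_c)\int_\Sigma SV_\phi^2+\mathcal R,
\end{equation}
where $|\mathcal R|\le C\big(\mathcal E_1+(\mathcal E_1\mathcal E_2)^{1/2}+\|\omega g\|_{L^2}^2\big)$. There is no term on $\Gamma$, because $y-\theta_c$ and $V_y$ vanish there.

Since $\theta_s\ne\theta_*$, we have $W(\theta_c)\ne0$. By \eqref{mach}, $((y-\theta_c)W)'>0$ at any zero of $W$. So for $K$ large, the coefficient of $V_t^2$ in \eqref{second} is positive on $[\theta_c,\theta_s]$. Set $N=N_1+\delta N_2$, and choose first $\delta$ and then $\delta_0$ small. For some $c_2>0$,
\begin{equation}\label{both}
\int_\Omega\omega\cL v\,NV\ge c_2(\mathcal E_1+\mathcal E_2)-C\|\omega g\|_{L^2}^2 .
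\end{equation}

It remains to treat $a$. By Sobolev embedding, $\|a\|_{C^1}\le C\eps_1$. Thus $\omega a^{ij}v_{ij}=a^{ij}V_{ij}+O(\eps_1)(|V|+|\p V|)$. Writing $N=N^h\p_h+N^0$, we have
\[
a^{ij}V_{ij}\,NV=\p_i\big(a^{ij}V_j\,NV\big)-\tfrac12\p_h\big(N^ha^{ij}V_iV_j\big)+O(\eps_1)(V^2+|\p V|^2).
\]
The flux through $\Gamma$ vanishes, since $a^{yj}=0$ and $N^y=0$ there. The flux through $\Sigma$ is $O(\eps_1)(V^2+|\p V|^2)$. For small $\eps_1$, all these terms are absorbed in \eqref{both}. The Cauchy--Schwarz inequality for $\int\omega f\,NV$ now gives \eqref{est} for $k=0$.

\smallskip
\emph{Step 2: higher derivatives.} The derivatives $\p_t,\p_\phi$ commute with $\cL$ and with both boundary conditions. Apply Step 1 to the tangential derivatives $\p^\beta v$ with $|\beta|\le k$. When $|\beta|=k$, replace the last derivative by a difference quotient and pass to the limit.

In three dimensions, $H^{2-i}\cdot H^i\subset L^2$ for $i=0,1,2$. Hence
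\[
\|[\p^\beta,a^{ij}]v_{ij}\|_{L^2(\Omega_l)}+\|a^{ij}v_{ij}\|_{H^{k-1}(\Omega_l)}\le C\eps_1\|v\|_{H^{k+1}(\Omega_l)} .
\]
Since $P>0$, the equation expresses $v_{yy}$ through $f$, $a^{ij}v_{ij}$, $v_y$ and tangential derivatives. Induction on the number of $y$-derivatives then bounds all derivatives of order at most $k+1$. The terms carrying $\eps_1$ are absorbed, and (a) follows.

\smallskip
\emph{Step 3: existence.} First let $f\in H^3(\Omega)$ and $g\in H^3(\Sigma)$. Let $(\xi,j)$ be the Fourier variables dual to $(t,\phi)$, and let $\Pi$ be the projection onto $|\xi|+|j|\le\Lambda$. For $0\le\sigma\le1$, consider
\begin{equation}\label{galerkin}
\cL v=\sigma\Pi(a^{ij}v_{ij})+\Pi f,\qquad \cB v=\Pi g,
\end{equation}
in the space of $v\in H^2(\Omega)$ with $v=\Pi v$ and $v_y=0$ on $\Gamma$.

For $\sigma=0$, the Fourier transform reduces \eqref{galerkin} to the inhomogeneous form of \eqref{pencil}--\eqref{robin} with $\mu=1+i\xi$. By Theorem \ref{spec}, these problems are uniquely solvable. Their solution operators are bounded on the compact set of frequencies involved. So \eqref{galerkin} is uniquely solvable for $\sigma=0$.

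For $\omega\equiv1$, the self-adjoint projection $\Pi$ commutes with $N$. Hence Step 1 applies to \eqref{galerkin}, uniformly in $\sigma$ and $\Lambda$. Together with the equation, it bounds $\|v\|_{H^2}$ by a constant depending on $\Lambda$ times the $L^2$ norm of the data. The method of continuity gives a solution for $\sigma=1$.

Since $a^{yy}=0$ and $v=\Pi v$, the equation shows successively that $v\in H^3$ and $v\in H^4$. Step 2 bounds $v$ in $H^4(\Omega)$, uniformly in $\Lambda$. A weak limit as $\Lambda\to\infty$ solves \eqref{linear}.

For general data, cut off $f$ and $g$ smoothly at large $|t|$. By (a), the corresponding solutions satisfy $\|v\|_3\le C\|f,g\|_3$ uniformly, and a local weak limit solves \eqref{linear}. Uniqueness follows from (a).
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $\mathcal K$ be the set of $v$ with $\|v\|_3\le C_1\eps$ and $v_y=0$ on $\Gamma$. It is complete for the norm $\|\cdot\|_2$. For $v\in\mathcal K$, evaluate $a,F,G$ at $(z,v,\p v)$. The spaces $H^2$ and $H^3$ on $\Omega_l$ and $\Sigma_l$ are algebras. So Lemma \ref{fixed} and the usual estimates for compositions give
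\[
\sup_l\|a\|_{H^3(\Omega_l)}\le C(\eps+\|v\|_3),\qquad \|F,G\|_3\le C(\eps+\|v\|_3^2).
\]
By Lemma \ref{fixed}(i), Proposition \ref{linprop} applies. Let $v^+$ be the solution of \eqref{linear} with this $a$ and with $(f,g)=(F,G)$. If $C_1$ is large and $\eps_0$ is small, then $v^+\in\mathcal K$.

Now take $v_1,v_2\in\mathcal K$, possibly for different data of size at most $\eps$. The difference $v_1^+-v_2^+$ solves \eqref{linear} with coefficient $a_1$ and
\[
f=(a_1^{ij}-a_2^{ij})\p_i\p_jv_2^++F_1-F_2,\qquad g=G_1-G_2 .
\]
Here $[f,g]_{2,l}\le C\eps[v_1-v_2]_{2,l}+C\sup_{|\tau-l|\le C}E_{12}(\tau)$. Hence
\begin{equation}\label{contract}
\|v_1^+-v_2^+\|_{2,\omega_T}\le C\eps\|v_1-v_2\|_{2,\omega_T}+C\|\omega_TE_{12}\|_{L^2(\R)} .
\end{equation}

\emph{Part {\rm(a)}.} For fixed data, \eqref{contract} shows that $v\mapsto v^+$ is a contraction of $\mathcal K$. Its fixed point solves \eqref{nl}. Since $H^4(\Omega_l)\subset C^2(\bar\Omega_l)$, we obtain \eqref{bound}. The density increases across the shock by continuity.

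Let $\tilde v$ be another solution, small in $C^2$. Then $v-\tilde v$ solves \eqref{linear} with the coefficient $a$ of $v$, and with $f,g$ bounded pointwise by a small multiple of $|v-\tilde v|+|\p(v-\tilde v)|$. Estimate \eqref{est} with $k=0$ gives $\tilde v=v$.

\emph{Part {\rm(b)}.} Apply \eqref{contract} to the two fixed points. Since $H^3(\Omega_l)\subset C^1(\bar\Omega_l)$, the $C^1$ norm of $v_1-v_2$ on any bounded interval about $t=T$ is bounded by the right side of \eqref{diff}. The position and the velocity are smooth functions of $(z,v,\p v)$ and the data, and they are Lipschitz in $z$ by \eqref{bound}. This gives \eqref{diff}.

\emph{Part {\rm(c)}.} The coefficients in \eqref{nl} are unperturbed for $t\le T_0:=\log r_1-C$. Comparing with the zero solution in \eqref{contract} shows that $[v]_{2,l}$ decays exponentially as $l\to-\infty$. On $t<T_0$, the function $v$ solves \eqref{linear} with $|f|,|g|\le C\eps(|v|+|\p v|)$.

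Repeat Step 1 on $t<T_0$ with $\omega\equiv1$. The right side of \eqref{both} acquires a term on the slice $t=T_0$, equal to
\[
\tfrac12\int W(v_t+3v)^2+\tfrac12\tilde Q_1(v)+\tfrac32\kappa\int_{y=\theta_s}v^2,
\]
up to errors $O(\delta+\eps)\|(v,\p v)(T_0)\|_{L^2}^2$, including those due to $a$. For $\theta_s<\theta_*$ we have $W>0$ on $[\theta_c,\theta_s]$. So the total slice term is nonnegative when $\delta$ and $\eps$ are small. Hence $v=0$ for $t<T_0$. \qed

\appendix
\section{Proof of inequalities}\label{app}

{\bf 1. Inequality \eqref{prandtl}.}
Let $R=\rho_s/\rho_0=w_0/w_s>1$. Since $c$ is nondecreasing in $\rho$,
\[
\tfrac12w_sw_0(R-R^{-1})=h(\rho_s)-h(\rho_0)\le c_s^2\log R\le\tfrac12c_s^2(R-R^{-1}).
\]
This proves \eqref{prandtl}. In particular, $c_s^2-w_s^2\ge w_s\Delta$.

\medskip
{\bf 2. The two ends of the family.}
Put $L=c^2-w^2$. Since $U_R>0$, we have $u\ge w\cot\theta$, and so $L'\le-2wu\le-2w^2\cot\theta$. By \eqref{tm} and \eqref{ids}, $(\log U_R)'=-c^2\cot\theta/L$. Therefore
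\[
\Big(\log\frac{U_R\sin\theta}{\sqrt L}\Big)'=-\frac{w^2\cot\theta}{L}-\frac{L'}{2L}\ge0 .
\]
The density is bounded by its stagnation value. So $c$ is bounded above and $w_s$ is bounded below, uniformly in $\theta_s$. Comparing with the value at the shock gives $U_R\sin\theta\le C\Delta^{1/2}\cos\theta_s$. With \eqref{mono}, this yields
\[
U_R^2\le C\Delta^{1/2}\cos\theta_s .
\]
Thus $U_R\to0$ uniformly in the layer, both as $\theta_s\downarrow\theta_M$ and as $\theta_s\uparrow\pi/2$.

The oscillation of $U_3$ across the layer also tends to $0$. In the first limit, it is at most $U_R(\theta_c)\tan\theta_s$ by \eqref{ids}. In the second, $U_3'=c^2U_R/L$, and $L\ge w_s\Delta$ is bounded below.

In both cases $U_3(\theta_s)$ has a positive limit, so $\tan\theta_c=(U_R/U_3)(\theta_c)\to0$. In the first case $U$ tends uniformly to the incoming velocity, so the layer is supersonic.

\medskip
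{\bf 3. Inequality \eqref{hardy}.}
If $W\le0$, take $\kappa_0=0$. Otherwise, by \eqref{mach}, the set where $W\ge0$ is an interval $[\theta_1,\theta_s]$. Define
\[
H=e^B\rho w\sin\theta\,\frac{M^2-1}{u}.
\]
Then $H(\theta_1)=0$, because either $w=0$ or $M=1$ there. Using \eqref{B}, $(\rho w\sin\theta)'=2\rho u\sin\theta$ and $u'=-w$, we find on $[\theta_1,\theta_s]$ that
\[
H'=W+e^B\rho\sin\theta\,\Big((M^2-1)\frac{q^2}{u^2}+\frac wu(M^2)'\Big)\ge W .
\]
Since $w<c$, we have $w^2(q^2-c^2)\le c^2u^2$, and hence
\[
H^2=PW\,\frac{w^2(q^2-c^2)}{c^2u^2}\le PW .
\]
With all integrals over $(\theta_1,\theta_s)$, it follows that
\begin{align*}
\int W|v|^2\le\int H'|v|^2&=H(\theta_s)|v(\theta_s)|^2-2\Re\int H\bar vv'\\
&\le H(\theta_s)|v(\theta_s)|^2+\tfrac12\int W|v|^2+2\int P|v'|^2 .
\end{align*}
This gives \eqref{hardy} with $\kappa_0=H(\theta_s)$. Finally, $\tan\theta_s=w_0/u_s$, so \eqref{prandtl} and $w_s<c_s$ give
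\[
H(\theta_s)=\kappa\,\frac{w_sw_0}{c_s^2}\cdot\frac{q_s^2-c_s^2}{u_s^2}<\kappa .
\]

\end{document}
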